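\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\K}{{\overline{\mathcal K}}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\QQ}{{\mathcal Q}}
\newcommand{\HS}{{\mathcal S}}
\newcommand{\cM}{{\check M}}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Poly}{Poly}
\DeclareMathOperator{\Tot}{Tot}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
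\newtheorem{definition}[thm]{Definition}

\begin{document}

\title[Homology spheres and calculus of functors]{Finite type invariants of homology spheres and calculus of functors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We associate to every integral homology $3$-sphere a loop in the Taylor tower for the space of long knots in $\R^3$. In each stage of the tower, the homotopy class of this loop is an additive finite type invariant. We show that in stage $n+1$ it is a universal rational additive invariant of type $n$. Thus the tower whose components classify rational finite type invariants of knots classifies those of homology spheres through its fundamental group. This answers a question of Voli\'c.
\end{abstract}

\maketitle

\section{Introduction}

There are two classical families of finite type invariants, Vassiliev's for knots and Ohtsuki's for homology $3$-spheres. The first has found a home in homotopy theory. Voli\'c \cite{Vo} proved that the algebraic Taylor tower for the space of long knots carries exactly the rational Vassiliev invariants. Later work \cite{BCKS,BH,Kos} showed that the components of the tower itself give additive finite type invariants, and that these are rationally universal. In \cite[\S6.5]{Vo}, Voli\'c asks whether finite type invariants of homology spheres also factor through calculus of functors. The difficulty is that a homology sphere is not an embedding, so there is no evident functor to approximate.

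In this paper we show that all rational finite type invariants of homology spheres do factor in this way, and that no new tower is needed.

Let $\K$ be the space of long knots in $\R^3$ modulo immersions, and let $T_r$ be the $r$th stage of its Taylor tower. The group $\pi_1T_r$ is finitely generated and abelian. Given a homology sphere $M$, write $\cM=M\setminus\{\infty\}$ as $\R^3$ with the unit ball replaced by a homology ball. A vertical line carried once around this ball is a loop of long knots in $\cM$. The tower for knots in $\cM$ is built from the configuration spaces of $\cM$. These have the same homology as the configuration spaces of $\R^3$, and the latter are simply connected. So there is an essentially unique retraction from the tower for $\cM$ to the tower for $\R^3$. It takes our loop to a class
$$
\rho_r(M)\in\pi_1T_r .
$$
The precise definition is in \S\ref{S:Loop}. It uses no surgery presentation, Lie algebra or integral, and it is made over the integers.

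\begin{thm}\label{T:FiniteType}
For every $r$, the invariant $\rho_r$ is additive under connected sum and is of finite type.
\end{thm}

Let $\Pi_r\subset\pi_1T_r$ be the subgroup generated by the classes $\rho_r(M)$. Let $\PP_n$ be the space of additive rational invariants of type $n$, indexed so that the Casson invariant has type $1$. Our main result is the following.

\begin{thm}\label{T:Main}
Composition with $\rho_{n+1}$ gives an isomorphism
$$\Hom(\Pi_{n+1},\Q)\cong\PP_n.$$
Two homology spheres $M$ and $M'$ have the same rational invariants of type $n$ if and only if $\rho_{n+1}(M)-\rho_{n+1}(M')$ has finite order.
\end{thm}

The same stage $T_{n+1}$ therefore classifies rational type $n$ invariants of knots by $\pi_0$ and of homology spheres by $\pi_1$. For example, $T_2\simeq\Omega^2S^2$, so $\rho_2(M)\in\pi_3S^2$ is a Hopf invariant. By the theorem it is a fixed nonzero multiple of the Casson invariant.

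\begin{cor}\label{C:LMO}
The classes $\rho_r(M)$, $r\geq1$, taken modulo torsion, determine and are determined by the Le--Murakami--Ohtsuki invariant of $M$. In particular they determine the Witten--Reshetikhin--Turaev invariants of $M$ for all simple Lie algebras.
\end{cor}

The proofs have three ingredients.
\begin{itemize}
\item A weight system $w$ on connected trivalent graphs with $2n$ vertices defines a $1$-cocycle on $T_{2n+1}$. Its value on $\rho_{2n+1}(M)$ is $\pm2n\,w(z_n(M))$, where $z_n$ is the Kontsevich--Kuperberg--Thurston integral (Proposition~\ref{P:Formula}).
\item The resulting homomorphism descends to stage $n+1$, by Koszul duality (Proposition~\ref{P:Descend}).
\item Chains on configuration spaces depend polynomially on surgeries (Proposition~\ref{P:Ghost}). This gives the finite type property over $\Z$ and the exact bound on the type over $\Q$.
\end{itemize}
Integration is used only in the first step. We do not prove universality for invariants with torsion coefficients; see \S\ref{S:Questions}.

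Several earlier ideas enter. It is known that trivalent graphs occur in the rational homotopy of the tower: attaching one hair maps Kontsevich's graph complex to the hairy graph complex, as studied by Turchin and Willwacher \cite{TW} and by Fresse, Turchin and Willwacher \cite{FTW}. Our cocycles are modeled on this map and on Turchin's Hodge decomposition \cite{Tu1}. The Chern--Simons partition function appears in the real models for configuration spaces of Campos and Willwacher \cite{CW}. Krannich and Kupers \cite{KK} treat the diagram of configuration spaces as an invariant of a manifold, and Budney and Gabai \cite{BG} study diffeomorphisms by sweeping with arcs. What we add is the passage from an individual $3$-manifold to an integral homotopy class, and the determination of what this class measures.

\section{Finite type invariants of homology spheres}\label{S:FT}

We use the formulation of Goussarov and Habiro; see \cite{GGP,Ha}. Let $\HS$ be the monoid of oriented integral homology $3$-spheres under connected sum.

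A \emph{$Y$-surgery} removes a genus three handlebody $H$ from $M$ and glues in a handlebody $H'$ with the same boundary, using a certain diffeomorphism which acts trivially on homology. In particular
$$
L=\ker(H_1\partial H\to H_1H)=\ker(H_1\partial H\to H_1H').
$$
Given $Y$-surgeries on disjoint handlebodies $H_1,\dots,H_N\subset M$ and a subset $S\subset\{1,\dots,N\}$, let $M_S$ be the result of performing those indexed by $S$.

\begin{definition}
A function $v$ from $\HS$ to an abelian group has \emph{degree less than $N$} if $\sum_S(-1)^{|S|}v(M_S)=0$ for all such collections of $N$ surgeries. It is of \emph{finite type} if this holds for some $N$, and of \emph{type $n$} if it holds for $N=2n+1$.
\end{definition}

For rational invariants the odd degrees give nothing new \cite{GGP}:
\begin{equation}\label{E:Odd}
\text{a rational invariant of degree less than $2n+2$ is of type $n$.}
\end{equation}

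Let $\A_n$ be the real vector space spanned by oriented trivalent graphs with $2n$ vertices, modulo antisymmetry and the IHX relation. We take an orientation to be an ordering of the vertices and a direction on each edge, up to an even number of changes. This is equivalent to the usual cyclic orientation at the vertices \cite{KT}. Let $\A_n^c\subset\A_n$ be spanned by the connected graphs, and let $\W_n$ be its dual. We call the elements of $\W_n$ \emph{weight systems}.

\section{Configuration space integrals}\label{S:Integrals}

\subsection{Compactifications}

Write $\cM=B_M\cup(\R^3\setminus D^3)$, where $B_M$ is a homology ball. Framings of $\cM$ which are standard outside $B_M$ are classified up to homotopy by a relative Pontryagin number $p_1\in4\Z$, which is additive under connected sum \cite{Les1}. We always use the \emph{canonical} framing, the one with $p_1=0$.

For a finite set $V$, let $\F(V)$ be the Fulton--MacPherson compactification of $\Conf_V(\R^3)$ modulo translation and dilation. It is a point if $|V|\leq1$ and has dimension $3|V|-4$ otherwise. Let $F_M(V)$ be the compactified space of configurations of $V\sqcup\{\infty\}$ in $M$ with the last point fixed at $\infty$. This is a compact manifold with corners whose interior is $\Conf_V(\cM)$. Its codimension one faces are
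\begin{equation}\label{E:Faces}
F_M(V/A)\times\F(A),\ \ |A|\geq2,
\qquad\text{and}\qquad
F_M(V\setminus A)\times\F(A\sqcup *),\ \ A\neq\emptyset .
\end{equation}
In the first, the points of $A$ collide, and the framing identifies the tangent space with $\R^3$. In the second, they escape to infinity, and $*$ is the position of $B_M$ and the remaining points as seen from afar. We write $j$ for the set $\{1,\dots,j\}$.

On $\F(V)$, let $\omega_{ab}$ be the pullback of the invariant unit volume form on $S^2$ by the direction from $a$ to $b$. A \emph{propagator} is a closed antisymmetric $2$-form on $F_M(2)$ which restricts on each face \eqref{E:Faces} to the corresponding form on the second factor. Propagators exist \cite{KT,Les1}. We choose one, and denote its pullbacks to $F_M(V)$ by $\omega_{ab}$ as well. For an oriented graph $\Gamma$ with vertex set $V$, put
$$
\omega_\Gamma=\prod_{\text{edges }a\to b}\omega_{ab},
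\qquad
Z_M(\Gamma)=\int_{F_M(V)}\omega_\Gamma .
$$
Multiple edges are allowed, and a graph with a loop is set to zero. The integral vanishes unless $\Gamma$ has $3|V|/2$ edges. Summing over connected trivalent graphs with $2n$ vertices, define
$$
z_n(M)=\sum_\Gamma\frac{Z_M(\Gamma)}{|\Aut\Gamma|}\,[\Gamma]\in\A_n^c .
$$
This construction is due to Kontsevich \cite{Ko}. The next theorem was proved by Kuperberg and Thurston \cite{KT}; see also Lescop \cite{Les1,Les2}.

\begin{thm}\label{T:KKT}
Each $z_n$ is an invariant of type $n$, and $z_n(S^3)=0$. The real invariants of type $n$ are exactly the linear functions of the part of $\exp(z_1+z_2+\cdots)$ which lies in $\A_0\oplus\dots\oplus\A_n$.
\end{thm}

\subsection{Graphs as cochains}

Let $\G(j)$ be the real vector space spanned by graphs with \emph{external} vertices $1,\dots,j$ and any number of \emph{internal} vertices. Internal vertices must have valence at least three, and each component must contain an external vertex. Orientations are as before, except that only the internal vertices are ordered. A graph with $e$ edges and $s$ internal vertices has \emph{degree} $2e-3s$ and \emph{complexity} $e-s$.

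The differential is $\delta=\delta_0+\delta_1$. Here $\delta_0$ is the signed sum of the contractions of edges joining two internal vertices, and $\delta_1$ that of edges joining an internal to an external vertex. There are also face maps $d_a\colon\G(j)\to\G(j-1)$. For $0<a<j$, the map $d_a$ merges the vertices $a$ and $a+1$. The maps $d_0$ and $d_j$ delete the first and the last vertex, respectively, if it is isolated, and are zero otherwise. With $\partial=\sum(-1)^ad_a$ we get a double complex. The \emph{total degree} of an element of $\G(j)$ is its degree minus $j$. Both differentials preserve complexity.

We will integrate over semi-algebraic chains, which form a monoidal model for singular chains \cite{HLTV}. To this end, give $M$ a Nash structure for which the chart at infinity is Nash. By approximation, take the framing to be semi-algebraic and of class $C^3$. Propagators of class $C^1$ then exist, and they suffice for every use of Stokes' theorem. The projections $F_M(V)\to F_M(j)$ and $\F(V)\to\F(j)$ are oriented semi-algebraic bundles \cite{CW,LV}, so a chain in the base has a preimage chain.

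For a graph $\Gamma$ with $j$ external vertices, let $I_M(\Gamma)$ be the cochain on $F_M(j)$ which integrates $\omega_\Gamma$ over the preimage of a chain. Define $I(\Gamma)$ on $\F(j)$, $j\geq2$, in the same way. These definitions make sense with no restriction on the valences. We recall two lemmas of Kontsevich \cite[Chapter 9]{LV}:
\begin{itemize}
\item[(K1)] $\int_{\F(V)}\omega_\Gamma=0$ for $|V|\geq2$, unless $\Gamma$ is a single edge;
\item[(K2)] $I(\Gamma)=0$ if $\Gamma$ has an internal vertex of valence at most two.
\end{itemize}

For an ordered set $A$, let $\F_1(A)\subset\F(A)$ be the closure of the configurations which lie in increasing order on a vertical line. It is an associahedron. We write $\Gamma_A$ for the subgraph induced on $A$, and $\Gamma/A$ for the result of collapsing it to a vertex.

\begin{prop}\label{P:Cochains}
Let $\Gamma\in\G(j)$.
\begin{enumerate}
\item $I_M$ is a cochain map on $\G(j)$.
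\item On the face $\F(j\sqcup*)\subset F_M(j)$ we have
$$I_M(\Gamma)=\sum_A\pm Z_M(\Gamma_A)\,I(\Gamma/A),$$
where $A$ runs over all sets of internal vertices, including the empty set, and becomes the external vertex $*$.
\item Let $A\subset j$. On $F_M(j/A)\times\F_1(A)$, the cochain $I_M(\Gamma)$ is pulled back from the first factor and is given by merging the vertices of $A$. On $F_M(j\setminus A)\times\F_1(A\sqcup*)$ it is also pulled back from the first factor. There it is given by deleting $A$ if all vertices of $A$ are isolated, and it is zero otherwise.
\end{enumerate}
\end{prop}

\begin{proof}
For (1), apply Stokes' theorem. The fiberwise boundary consists of collisions involving at most one external vertex, and of escapes of a set $A$ of internal vertices. By (K1), the collisions contribute $I_M(\delta\Gamma)$. An escape contributes nothing, because the edges meeting $A$ give a form of degree at least $3|A|$ on $\F(A\sqcup*)$, which has dimension $3|A|-1$.

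The preimage of a face of $F_M(j)$ is a union of faces \eqref{E:Faces}, one for each way of distributing the internal vertices between the two factors. On each of these, $\omega_\Gamma$ is a product of forms on the factors. This proves (2).

For (3) it remains to see that $I(\Gamma')$ vanishes on vertical configurations unless $\Gamma'$ has no edges and no internal vertices. By (K2) we may assume that its $s$ internal vertices have valence at least three. If $k$ external vertices are not isolated, then $\omega_{\Gamma'}$ has degree at least $3s+k$. Over vertical configurations it is pulled back from a semi-algebraic set of dimension at most $3s+k-2$, so its integrals vanish.
\end{proof}

\section{Taylor tower for the space of knots}\label{S:Tower}

\subsection{A cosimplicial model}

Three kinds of operations act on the spaces $F_M(j)$. One can replace a point by an infinitesimal vertical configuration, add a vertical configuration at infinity, or forget a point. These generate a topological category $\I$ with objects $j\geq0$ and morphism spaces
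$$
\I(j,k)=\coprod_{k_0+\dots+k_{j+1}=k}\F_1(k_0+1+k_{j+1})\times\F_1(k_1)\times\dots\times\F_1(k_j).
$$
The components are contractible, and $\pi_0\I$ is the simplex category $\Delta$. A functor on $\I$, which we call a \emph{diagram}, is thus a cosimplicial space up to coherent homotopy. We replace it by a strict one when convenient. Spaces of maps between diagrams are always derived.

Let $\I_r$ be the full subcategory on the objects $j\leq r$, and set
$$T_r(E)=\holim_{\I_r}E\simeq\Tot^rE.$$
The spaces $\F(j)$ form a diagram, and $T_r(\F)$ is the stage $T_r$ of the Taylor tower for $\K$ \cite{Si,Tu2}. It is a double loop space \cite{BW} and a finite homotopy limit of simply connected spaces of finite type. Hence $\pi_1T_r$ is finitely generated and abelian.

Let $W(j)\subset F_{S^3}(j)$ be the closure of the increasing configurations on a fixed vertical line. It is a $j$-dimensional disc, the cyclohedron. Since each $W(j)$ is contractible, a map of diagrams $W\to E$ determines a point of $T_r(E)$.

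Graph cocycles pair with the tower as follows. Let $\I_r'\subset\I_r$ consist of the morphisms which forget no point. As a set,
$$W(j)=\coprod_i\operatorname{int}W(i)\times\I'_r(i,j),$$
so $W$ is a free cell diagram on $\I_r'$ with one cell for each $j$. Consequently a $k$-chain in $\holim_{\I'_r}C_*E$ is a sequence of chains $y_j\in C_{j+k}E(j)$, $j\leq r$. Its differential consists of the boundaries of the $y_j$ and one term for each facet of $W(j)$.

Take $E=F_M$. By Proposition~\ref{P:Cochains}(3), a facet involving an associahedron of positive dimension pairs to zero with $I_M(\Gamma)$. The remaining $j+1$ facets give the face maps $d_a$. So a cocycle $c=\sum_{j\leq r}c_j$ of total degree one in $\G$ defines a linear function
\begin{equation}\label{E:Pairing}
H_1\bigl(\holim_{\I_r}C_*F_M\bigr)\longrightarrow H_1\bigl(\holim_{\I'_r}C_*F_M\bigr)\longrightarrow\R,
\qquad
\langle I_Mc,y\rangle=\sum_jI_M(c_j)(y_j).
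\end{equation}
For any pointed diagram $E$ there is a natural Hurewicz homomorphism
$$h\colon\pi_1T_r(E)\longrightarrow H_1\bigl(\holim_{\I_r}C_*(E;\R)\bigr).$$
For a loop given by a map $S^1\times W\to E$, the chains $y_j$ are the images of $S^1\times W(j)$.

\subsection{The loop of a homology sphere}\label{S:Loop}

We first record the homology of configuration spaces. A \emph{forest} on $j$ is a partially defined function $f\colon j\to j$ with $f(b)<b$. Let $|f|$ be the size of its domain and $R_f$ the complement of its domain.

\begin{lemma}\label{L:LH}
Let $U$ be a connected open subset of $\cM$ with finitely generated free homology. Let $\omega$ be an integral $2$-cocycle on $\Conf_2(U)$ which takes the value $1$ on a small sphere around the diagonal. Then capping with $\prod_b\omega_{f(b)b}$ and projecting gives a quasi-isomorphism
$$C_*\Conf_j(U)\longrightarrow\bigoplus_fC_{*-2|f|}(U^{R_f}).$$
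\end{lemma}

\begin{proof}
The fiber of $\Conf_j(U)\to\Conf_{j-1}(U)$ is $U$ with $j-1$ points removed. Since $U$ is not compact, the cohomology of the fiber is $H^*U\oplus\bigoplus_{a<j}\Z\omega_{aj}$. Apply the Leray--Hirsch theorem and induction on $j$.
\end{proof}

Such a cocycle always exists, because $\cM$ is acyclic. So an inclusion between acyclic open subsets of $\cM$ induces homology equivalences of configuration spaces.

Let $Y(j)=\F(j\sqcup*)\subset F_M(j)$ be the face where all points are at infinity. Let $X(j)\subset Y(j)$ be the open subset where no point lies in the direction $-e_1$ from $*$. We get diagrams
$$X\subset Y\subset F_M,$$
and the first two do not depend on $M$. Forgetting $*$ is an equivalence $X\to\F$, so we identify $T_r(X)$ with $T_r$.

Up to homotopy, $X(j)\to F_M(j)$ is the map of configuration spaces induced by the inclusion of an open half-space in $\cM$. It is therefore a homology equivalence. Simply connected spaces are local with respect to integral homology. Hence, for any diagram $E$ of simply connected spaces,
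\begin{equation}\label{E:Local}
\operatorname{Map}(F_M,E)\longrightarrow\operatorname{Map}(X,E)\quad\text{is a weak equivalence.}
\end{equation}
Taking $E=X$, we obtain a retraction $g_M\colon F_M\to X$, unique up to contractible choice.

For $p$ in the horizontal unit circle, place $*$ at the origin and a configuration on the vertical line through $p$. This defines a map $S^1\times W\to Y$, which lands in $X$ when $p=e_1$. It gives a loop $\sigma$ in $T_r(Y)$, based at the standard point of $T_r(X)$.

\begin{definition}
$\rho_r(M)=[g_M\circ\sigma]\in\pi_1T_r$.
\end{definition}

These classes are compatible with the maps $T_r\to T_{r-1}$.

\begin{prop}\label{P:Additive}
The map $\rho_r\colon\HS\to\pi_1T_r$ is a well-defined homomorphism.
\end{prop}

\begin{proof}
Two presentations of $\cM$ are related by a diffeomorphism which is the identity outside the homology ball. A homotopy of framings makes the spaces $F_M(j)\times[0,1]$ into a diagram, and \eqref{E:Local} applies to it. So $\rho_r(M)$ depends only on $M$.

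Suppose that the vertical line through $p\in\R^2$ stays in the standard part of $\cM$. The embedding $t\mapsto(p,(1+|p|)t)$ then induces a map $W\to F_M$. As $p$ goes to infinity, these maps converge to those defining $\sigma$. In particular $\sigma$ is null-homotopic in $T_r(F_{S^3})$.

Now form $M\#M'$ by replacing two small balls, centered at $\pm e_2/2$, by $B_M$ and $B_{M'}$. Moving the lines in the plane shows that $\sigma$ is homotopic in $T_r(F_{M\#M'})$ to a product $\sigma_1\sigma_2$. Each factor comes in from the direction $e_1$ and closely encircles one of the two balls. Say $\sigma_1$ encircles $B_M$.

Remove $B_{M'}$, together with a closed tube running from it to infinity in the direction $-e_1$. The configurations in the complement form a diagram $F'$ which contains $X$ and carries $\sigma_1$. It is a subdiagram of both $F_{M\#M'}$ and $F_M$. The complement is acyclic, so $X\to F'$ is a homology equivalence. Hence $g_{M\#M'}$ and $g_M$ agree on $F'$, up to homotopy relative to $X$. In $T_r(F_M)$ the loop $\sigma_1$ is homotopic to $\sigma$, so it contributes $\rho_r(M)$. In the same way $\sigma_2$ contributes $\rho_r(M')$.
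\end{proof}

\section{Surgery and configuration spaces}\label{S:Surgery}

Fix $Y$-surgeries on disjoint handlebodies $H_1,\dots,H_N\subset B_M$. There are framings of the $H_i'$, agreeing near the boundary with that of $\cM$, for which every $\cM_S$ is canonically framed \cite{KT,Les2}. Indeed, the regluing preserves spin structures, so the framing extends over $H_i'$. The number $p_1$ is then an affine function of $S$, and its $i$th coefficient can be removed by changing the framing in a ball in $H_i'$.

Regard the subsets $S$ as the vertices of the cube $Q=\{0,1\}^N$, and let $\QQ$ be the poset of faces of $Q$. On a face $q$, each coordinate is either \emph{fixed} or \emph{free}. Choose a vertex $S$ of $q$, and let $\cM_q$ be $\cM_S$ with the $i$th handlebody removed for each free coordinate $i$. Let $F_q\subset F_{M_S}$ be the open subdiagram of configurations which avoid these handlebodies. Neither depends on the choice of $S$. Both are contravariant in $q$, and $X\subset Y\subset F_q$.

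Let $\Phi^0(q)$ be the free abelian group on the vertices of $q$. Let $\Phi^d(q)\subset\Phi^0(q)$ be spanned by the alternating sums of the vertices of the $d$-dimensional faces of $q$. This is a decreasing filtration with free quotients. For an abelian group $A$,
\begin{equation}\label{E:Poly}
\Poly_d(q,A)=\Hom\bigl(\Phi^0(q)/\Phi^{d+1}(q),A\bigr)
\end{equation}
is the group of polynomial functions of degree at most $d$ on the vertices of $q$.

For a contravariant functor $C$ from $\QQ$ to chain complexes, define the derived tensor product
$$\Phi^dC=C\otimes^{\mathbb L}_{\QQ}\Phi^d .$$
The functors $\Phi^0$ and $\Phi^N$ are sums of representable functors, so
$$\Phi^0C=\bigoplus_SC(S),\qquad\Phi^NC=C(Q),$$
and the map $\Phi^NC\to\Phi^0C$ is the alternating sum of the structure maps. If $C$ is constant, then $\Phi^dC=C\otimes\Phi^d(Q)$.

\begin{prop}\label{P:Ghost}
Fix $j,s\geq0$, and let $\bar C(q)=C_*\bigl(F_q(j)^s,X(j)^s\bigr)$, with integral or rational coefficients. Then $\Phi^0\bar C$ is acyclic, and every map $\Phi^{d+1}\bar C\to\Phi^d\bar C$ is zero on homology.
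\end{prop}

\begin{proof}
The first claim holds because $X(j)\to F_{M_S}(j)$ is a homology equivalence.

Call a functor \emph{$i$-supported} if it vanishes on all faces on which the $i$th coordinate is fixed. We first show that the second claim holds for such a functor $C$. Write faces as $(0,q')$, $(1,q')$ or $(*,q')$ according to the $i$th coordinate. Then $C$ is the quotient of the functor $(x,q')\mapsto C(*,q')$ by its part over $x=0$ and $x=1$. So $\Phi^dC$ is the derived tensor product, over the faces $q'$, of $C(*,q')$ with
$$\Phi^d(*,q')\big/\bigl(\Phi^d(0,q')\oplus\Phi^d(1,q')\bigr).$$
The denominator contains $\Phi^{d+1}(*,q')$. Hence $\Phi^{d+1}C\to\Phi^dC$ is null.

Call a functor \emph{split} if it is quasi-isomorphic to the direct sum of a constant functor and of $i$-supported functors for various $i$. It suffices to show that $q\mapsto C_*(F_q(j)^s)$ is split. Indeed, evaluation at a vertex shows that $C_*(X(j)^s)$ maps quasi-isomorphically to the constant summand, so that $\bar C$ is the sum of the others. Tensor products of split functors are split, so we may take $s=1$.

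\vskip 5pt\noindent
{\bf Step 1: one point.} The maps from $H_*\partial H_i$ to $H_*H_i$ and to $H_*H_i'$ are surjections of free abelian groups with the same kernel. So there is a chain equivalence $C_*H_i'\to C_*H_i$ which is the identity on $C_*\partial H_i$. These equivalences identify the functor $C_*\cM_q$ with $C_*(\cM\setminus\bigcup_{i\text{ free}}H_i)$. Since $\cM$ is acyclic, the Mayer--Vietoris sequence gives
\begin{equation}\label{E:Split}
C_*\cM_q\simeq\Z\oplus\bigoplus_iV_i\otimes\mathbf 1_i(q),
\qquad V_i=\widetilde C_*(\cM\setminus H_i).
\end{equation}
Here $\mathbf 1_i(q)$ is $\Z$ if $i$ is free on $q$, and is zero otherwise. The homology of $V_i$ is $L_i$ in degree one and $\Z[\partial H_i]$ in degree two. In particular $C_*(\cM_q^k)$ is split for every $k$.

\vskip 5pt\noindent
{\bf Step 2: a common propagator.} This step is a version of an argument in \cite{KT}. Put
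$$D=\hocolim_q\cM_q^2,\qquad D'=\hocolim_q\Conf_2(\cM_q).$$
By the Thom isomorphism there is an exact sequence
$$H_3D\longrightarrow\Z\longrightarrow H_2D'\longrightarrow H_2D\longrightarrow0,$$
where the first map is intersection with the diagonal and $\Z$ is generated by the small sphere.

The homotopy colimit of $\mathbf 1_i$ is $\Z$ in degree one. That of $\mathbf 1_i\otimes\mathbf 1_l$, for $i\neq l$, is $\Z$ in degree two. By \eqref{E:Split}, the homology of $D$ is free, and $H_3D$ is generated by the suspensions of the classes $\partial H_i\times x$, $x\times\partial H_i$ and $a\times b$. Here $x$ is a point and $a,b\in L_i$. Let $a$ bound the chain $E_a$ in $H_i$ and the chain $E_a'$ in $H_i'$, and put $x$ and $b$ on a parallel copy of $\partial H_i$ outside the handlebody. The generators are then represented by
$$(H_i-H_i')\times x,\qquad x\times(H_i-H_i'),\qquad(E_a-E_a')\times b.$$
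All of these miss the diagonal. So $\Z\to H_2D'$ is split injective, and there is an integral cocycle $\omega$ on $D'$ with value $1$ on the small sphere.

\vskip 5pt\noindent
{\bf Step 3: any number of points.} With this cocycle, the quasi-isomorphism of Lemma~\ref{L:LH} for $U=\cM_q$ is natural in $q$. Its target is split by Step 1, and $\Conf_j(\cM_q)\to F_q(j)$ is an equivalence.
\end{proof}

\section{Finite type invariants and the Taylor tower}

\subsection{Weight systems and cocycles on the tower}

Let $w\in\W_n$ with $n\geq1$. Summing over connected trivalent graphs with $2n$ vertices, put
$$\gamma=\sum_\Gamma\frac{w(\Gamma)}{|\Aut\Gamma|}\,\Gamma .$$
Then $Z_M(\gamma)=w(z_n(M))$, and the IHX relation for $w$ says that $\delta_0\gamma=0$. Let $b_1\in\G(1)$ be obtained from $\gamma$ by summing over the $2n$ ways of joining one vertex to a new external vertex. It has degree two and complexity $n+1$.

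\begin{lemma}\label{L:Cocycle}
There are elements $b_j\in\G(j)$, $2\leq j\leq2n+1$, in which all internal vertices are trivalent, such that $c_w=b_1+\dots+b_{2n+1}$ is a cocycle of total degree one.
\end{lemma}

\begin{proof}
Let $\N^m(j)\subset\G(j)$ consist of the elements of degree $m$ and complexity $n+1$ which are killed by $\delta_0$ and have only trivalent internal vertices. The graphs involved have $m$ half-edges at external vertices and $2n+2-m$ internal vertices.

Suppose that $\delta_0x=0$ and that $\delta_1x$ has only trivalent internal vertices. From $\delta^2=0$ we get $\delta_0\delta_1x=-\delta_1^2x$. Every graph on the left has a four-valent internal vertex, and no graph on the right does. So both sides vanish. It follows that $\delta$ maps $\N^m(j)$ to $\N^{m+1}(j)$.

The same argument applies to $b_1$. The element $\delta_0b_1$ is obtained from $\delta_0\gamma=0$ by attaching the new edge at every vertex, with the four-valent vertex counted twice. Thus $\delta_0b_1=0$ and $\delta b_1\in\N^3(1)$. Also $\partial b_1=0$.

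Next we compute the $\partial$-homology of $\N^m$. Cutting the graphs open at the external vertices gives
$$\N^m(j)=U_m\otimes_{\Sigma_m}(\R^j)^{\otimes m},$$
where $U_m$ is the space of $\delta_0$-closed combinations of the resulting unitrivalent graphs with $m$ numbered legs. An edge with both ends at the same external vertex vanishes on the right by antisymmetry, as it does on the left. With their face maps, the spaces $\R^j$ are the reduced chains on the standard simplicial circle. Their $m$th tensor powers are the reduced chains on a simplicial $m$-sphere. Hence $\partial$ is exact at $\N^m(j)$ whenever $j\neq m$.

Now suppose that $\delta b_j\in\N^{j+2}(j)$ is a $\partial$-cycle, as it is for $j=1$. By exactness there is $b_{j+1}\in\N^{j+2}(j+1)$ whose $\partial$-boundary cancels it in the total complex. Then $\partial\delta b_{j+1}=\pm\delta^2b_j=0$, so the process continues. It ends with $b_{2n+1}$, which has no internal vertices and is killed by $\delta$.
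\end{proof}

Using $X\subset F_{S^3}$ and the pairing \eqref{E:Pairing}, define a homomorphism
$$v_w\colon\pi_1T_{2n+1}\longrightarrow\R,\qquad v_w(x)=\langle I_{S^3}c_w,h(x)\rangle.$$

\begin{prop}\label{P:Formula}
We have $v_w(\rho_{2n+1}(M))=\pm2n\,w(z_n(M))$, with a sign independent of $M$.
\end{prop}

\begin{proof}
We compare $I_Mc_w$ and $I_{S^3}c_w$ on $Y$ by means of Proposition~\ref{P:Cochains}(2). The terms with $A=\emptyset$ do not depend on $M$. A term with $A\neq\emptyset$ vanishes unless $\Gamma_A$ has $3|A|/2$ edges. For a graph in $b_j$, $j\geq2$, this never happens, since the vertices of $A$ are trivalent and some edge leaves $A$. For a graph in $b_1$ it happens only when $A$ is the set of all internal vertices, since the graphs in $\gamma$ are connected. In that case $\Gamma/A$ is a single edge from $*$ to $1$. As $z_n(S^3)=0$, we get
\begin{equation}\label{E:Flux}
I_Mc_w-I_{S^3}c_w=\pm2n\,w(z_n(M))\,\omega_{*1}\qquad\text{on }Y.
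\end{equation}
The right side is a cochain on $Y(1)=S^2$ alone.

Let $y=h(\rho_{2n+1}(M))$, represented by chains $y_j$ on $X(j)$. The space $X(0)$ is a point, so $y_0=0$. Hence $y_1$ is a $2$-cycle in $X(1)=S^2\setminus\{-e_1\}$, and $\omega_{*1}$ vanishes on it. On the other hand, $\sigma$ maps $S^1\times W(1)$ onto $S^2$ with degree $\pm1$. Moreover $\langle I_{S^3}c_w,h(\sigma)\rangle=0$, since $\sigma$ is null-homotopic in $T_{2n+1}(F_{S^3})$.

Finally, $g_M$ is inverse on chains to the quasi-isomorphism $C_*X\to C_*F_M$. So $y$ and $h(\sigma)$ have the same image in $H_1(\holim C_*F_M)$. Using \eqref{E:Flux} twice,
$$
v_w(\rho_{2n+1}(M))=\langle I_{S^3}c_w,y\rangle=\langle I_Mc_w,y\rangle=\langle I_Mc_w,h(\sigma)\rangle=\pm2n\,w(z_n(M)).
$$
\end{proof}

\subsection{Descending the tower}

From now on we regard $X$, and all diagrams containing it, as pointed cosimplicial spaces.

\begin{prop}\label{P:Descend}
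The Hurewicz homomorphism $h$ on $\pi_1T_{2n+1}$ vanishes on the kernel of $\pi_1T_{2n+1}\to\pi_1T_{n+1}$.
\end{prop}

\begin{proof}
We use a natural filtration on the reduced real chains of a simply connected pointed space $E$. Let $A$ be the chain algebra of its loop group, and let $A_c=\tau_{\geq c}A$ be the truncation which keeps the homology in degrees at least $c$. Then $A_aA_b\subset A_{a+b}$. The complex $\widetilde C_*E$ is naturally equivalent to the reduced bar construction on $A_1$, and so inherits a decreasing filtration $\Lambda^cE$. This filtration is finite in each degree. The homology of $\Lambda^c/\Lambda^{c+1}$ in degree $c+k$ is the part of $\operatorname{Tor}_k^{H_*\Omega E}(\R,\R)$ of internal degree $c$.

We need two cases. If $E$ is $(n+2)$-connected, these quotients are acyclic for $c\leq n+1$, so $\Lambda^{n+2}E\simeq\widetilde C_*E$. If $E=X(j)\simeq\Conf_j(\R^3)$, then $H_*\Omega E$ is a Koszul algebra generated in degree one \cite{Be}. In this case the $c$th quotient has homology only in degree $2c$. So $\Lambda^{n+2}X(j)$ has no homology below degree $2n+4$.

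An element $x$ of the kernel is represented by a pointed map of $(2n+1)$-truncated cosimplicial spaces
$$S^1\wedge(\Delta^\bullet/\operatorname{sk}_{n+1}\Delta^\bullet)\longrightarrow X.$$
The source is levelwise $(n+2)$-connected. By naturality, $h(x)$ comes from $H_1(\Tot^{2n+1}\Lambda^{n+2}X)$. This group is zero, because $\Tot^{2n+1}$ lowers connectivity by at most $2n+1$.
\end{proof}

\subsection{The loop is an invariant of finite type}

Fix $r$. Let $G$ be the Kan loop group of a reduced simplicial model for $X$, so that $X\simeq BG$. It is a cosimplicial object in connected free simplicial groups. Write $\Gamma_c$ for its lower central series. By Curtis's theorem \cite{Cu}, the connectivity of $\Gamma_c$ tends to infinity with $c$. So for some $c$, depending only on $r$,
\begin{equation}\label{E:Curtis}
\pi_1T_r\cong\pi_0\Tot^r(G/\Gamma_{c+1}).
\end{equation}

We will show that the retractions $g_{M_S}$ can be chosen to depend polynomially on $S$. To say this for a nonabelian target we use the cube groups of Host and Kra; see \cite[Appendix B]{GTZ}. Let $K=K_0\supset K_1\supset\cdots$ be a filtered group with $[K_a,K_b]\subset K_{a+b}$. Consider the functions on the vertices of a cube $q$ which equal a fixed element of $K_a$ on a face of codimension $a$ and equal $1$ elsewhere. Let $\Poly(q,K)$ be the group they generate. It has the following properties.
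\begin{itemize}
\item It is a contravariant functor of $q$, by restriction to faces.
\item Each element is uniquely an ordered product of such generators, one for each face containing the last vertex of $q$.
\item The $a$-fold differences of its elements take values in $K_a$.
\end{itemize}

\begin{prop}\label{P:Integral}
With $c$ as in \eqref{E:Curtis}, the invariant $\rho_r$ has degree less than $N$ whenever $N>(2c-1)(r+2)$.
\end{prop}

\begin{proof}
Put $d_0=0$ and $d_k=(2k-1)(r+2)$ for $k\geq1$. Filter $K=G/\Gamma_{k+1}$ by letting $K_a$ be the image of $\Gamma_l$ for $d_{l-1}<a\leq d_l$. Since $d_l+d_m\leq d_{l+m}$, this is a filtration of the required kind. Let $P_k(q)=\Poly(q,G/\Gamma_{k+1})$. We construct, by induction on $k$, maps
$$\phi_k\colon F_q\longrightarrow BP_k(q)$$
of functors on $\Delta_{\leq r}\times\QQ^{op}$ which restrict on $X\simeq BG$ to the map given by constant functions. For $k=0$ the target is a point.

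Let $A=\Gamma_k/\Gamma_{k+1}$. In defining the filtration on $G/\Gamma_{k+1}$, we may replace $d_k$ by any $d\geq(2k-2)(r+2)$ without losing the commutator condition. Call the resulting cube group $P_{k,d}$. By unique factorization, there is a central extension
$$1\longrightarrow\Poly_d(q,A)\longrightarrow P_{k,d}(q)\longrightarrow P_{k-1}(q)\longrightarrow1 .$$
The obstruction to lifting $\phi_{k-1}$, relative to $X$, is a homotopy class of maps from $\bar C(q)=C_*(F_q,X)$ to $\Poly_d(q,A)[2]$. By \eqref{E:Poly} and adjunction, this is the same as a map of $r$-truncated cosimplicial chain complexes
$$
o_d\colon\ \Phi^{d+1}\bar C[1]\simeq\operatorname{cone}(\Phi^{d+1}\bar C\to\Phi^0\bar C)\longrightarrow A[2].
$$
Here we have used that $\Phi^0\bar C$ is acyclic. By naturality of the extension, $o_{d+1}$ is the composite of $o_d$ with $\Phi^{d+2}\bar C\to\Phi^{d+1}\bar C$. The latter is zero on homology, by Proposition~\ref{P:Ghost}.

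The category of $r$-truncated cosimplicial abelian groups is equivalent to that of cochain complexes in degrees $0,\dots,r$, and has global dimension $r+1$. In its derived category, a composite of $r+2$ maps which are zero on homology is therefore zero \cite{Ch}. So $o_d=0$ for $d=(2k-2)(r+2)+(r+2)=d_k$, and $\phi_k$ exists.

At a vertex $S$ we have $P_c(S)=G/\Gamma_{c+1}$. By \eqref{E:Local}, the map $\phi_c$ is there homotopic, relative to $X$, to $g_{M_S}$ followed by the projection. The loop $\phi_c\circ\sigma$ at the top face $Q$ is thus an element of $\pi_0\Tot^rP_c(Q)$ whose value at each vertex $S$ is $\rho_r(M_S)$.

The $N$-fold difference is a word in the values at the vertices. It is identically $1$ on $P_c(Q)$, since $N>d_c$. The functor $\pi_0\Tot^r$ preserves products, so the same word in the elements $\rho_r(M_S)$ is trivial. In the abelian group $\pi_1T_r$, this word is $\pm\sum_S(-1)^{|S|}\rho_r(M_S)$.
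\end{proof}

Over $\Q$ the problem can be made linear, and this gives the exact bound.

\begin{prop}\label{P:Rational}
The invariant $\rho_r\otimes\Q$ is of type $r-1$.
\end{prop}

\begin{proof}
For a pointed space $E$, the loop space $\Omega E$ is the totalization of the cobar construction $s\mapsto E^s$. So for a pointed diagram $E$ there is a natural map of sets
$$
\kappa\colon\pi_1T_r(E)\longrightarrow H_0\bigl(\Tot^r_j\Tot^r_s\,\widetilde C_*(E(j)^s;\Q)\bigr).
$$
We first show that, for $E=X$, the map $\pi_1T_r\to\pi_1T_r\otimes\Q$ is $\kappa$ followed by a linear map.

Each $X(j)$ is simply connected. By the Eilenberg--Moore theorem, the fiber of $\widetilde C_*\Omega X(j)\to\Tot^r_s\widetilde C_*(X(j)^s)$ has no homology below degree $r+1$. So the target of $\kappa$ is $H_0(\Tot^r\widetilde\Q[G])$, where $\widetilde\Q[G]=\Q[G]/\Q$. Let $\mathfrak g$ be the Malcev Lie algebra of $G/\Gamma_{c+1}$, taken levelwise, with $c$ as in \eqref{E:Curtis}. The logarithm extends to a linear map $\widetilde\Q[G]\to\mathfrak g$. Rationalization commutes with finite homotopy limits of nilpotent spaces on each component. Hence $\pi_1T_r\otimes\Q$ is the exponential of the nilpotent Lie algebra $\pi_0\Tot^r\mathfrak g$. The group is abelian, so it coincides with its Lie algebra, and the logarithm is the required linear map.

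By \eqref{E:Odd}, it now suffices to show that
\begin{equation}\label{E:Kappa}
\sum_S(-1)^{|S|}\kappa(\rho_r(M_S))=0\qquad\text{for }N=2r.
\end{equation}
Let $C(q)=\widetilde C_*(F_q(j)^s;\Q)$, regarded as a bicosimplicial object. Let $C_X$ be the constant subfunctor coming from $X$, and put $\bar C=C/C_X$. Write $\mathbb H$ for $H_0\Tot^r\Tot^r$. The loop $\sigma$ gives a class $\kappa(\sigma)$ in $\mathbb H(C(Q))=\mathbb H(\Phi^NC)$. The left side of \eqref{E:Kappa} is its image under
$$
\Phi^NC\longrightarrow\Phi^1C\longrightarrow\Phi^0C\simeq\bigoplus_SC_X\xrightarrow{\ \text{sum}\ }C_X .
$$
The sum vanishes on $\Phi^1C_X=C_X\otimes\Phi^1(Q)$. So it is enough to show that $\kappa(\sigma)$ maps to zero in $\mathbb H(\Phi^1\bar C)$.

Filter the double totalization by $j+s$. The layers are sums of shifts of normalized terms, which are natural direct summands of the values at $(j,s)$. Since $\bar C=0$ when $j=0$ or $s=0$, only the $2r-1$ layers with $2\leq j+s\leq2r$ can be nonzero. By Proposition~\ref{P:Ghost}, each map $\Phi^{d+1}\bar C\to\Phi^d\bar C$ is zero on the homology of every layer, and so raises the filtration on $\mathbb H$ by one. The map $\Phi^N\bar C\to\Phi^1\bar C$ is a composite of $2r-1$ such maps. It is therefore zero on $\mathbb H$.
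\end{proof}

\subsection{Proofs of the main theorems}

Theorem~\ref{T:FiniteType} is the combination of Propositions~\ref{P:Additive} and~\ref{P:Integral}.

\begin{proof}[Proof of Theorem~\ref{T:Main}]
By Propositions~\ref{P:Additive} and~\ref{P:Rational}, composition with $\rho_{n+1}$ maps $\Hom(\Pi_{n+1},\Q)$ to $\PP_n$. It is injective by the definition of $\Pi_{n+1}$.

Let $1\leq i\leq n$ and $w\in\W_i$. By Proposition~\ref{P:Descend}, the restriction of $v_w$ to $\Pi_{2i+1}$ factors through the quotient $\Pi_{i+1}$, which is also a quotient of $\Pi_{n+1}$. By Proposition~\ref{P:Formula}, there is then a homomorphism
$$
\zeta\colon\Pi_{n+1}\longrightarrow\A_1^c\oplus\dots\oplus\A_n^c
\qquad\text{with}\qquad
\zeta\circ\rho_{n+1}=(z_1,\dots,z_n).
$$
In particular the $z_i$ are additive.

Let $v\in\PP_n$. By Theorem~\ref{T:KKT}, $v$ is a real polynomial in $z_1,\dots,z_n$. Evaluating on the connected sum of $k$ copies of $M$ and comparing coefficients of $k$, we see that $v$ equals the linear part of this polynomial. So $v=f\circ\rho_{n+1}$ for a homomorphism $f\colon\Pi_{n+1}\to\R$. It takes rational values on generators, and hence everywhere. This proves surjectivity.

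If $M$ and $M'$ have the same rational invariants of type $n$, then $\rho_{n+1}(M)-\rho_{n+1}(M')$ is torsion by Proposition~\ref{P:Rational}. Conversely, if this difference is torsion, then $\zeta$ kills it. So $z_i(M)=z_i(M')$ for $i\leq n$, and all rational invariants of type $n$ agree by Theorem~\ref{T:KKT}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:LMO}]
The Le--Murakami--Ohtsuki invariant is a universal rational finite type invariant of homology spheres \cite{Le}. So the first statement follows from Theorem~\ref{T:Main}. This invariant determines the perturbative invariant for each simple Lie algebra \cite{KLO}. For homology spheres, the latter determines the quantum invariants \cite{HL}.
\end{proof}

\subsection{Some further questions}\label{S:Questions}

\begin{itemize}
\item Does every additive finite type invariant, with values in any abelian group, factor through some $\rho_r$? The factor $2n$ in Proposition~\ref{P:Formula} suggests that primes dividing $2n$ need special attention.

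\item Does the torsion of $\pi_1T_r$ carry information about homology spheres which is missed by all rational finite type invariants?

\item The loop $\sigma$ sweeps out a sphere. One can try to keep the whole sphere, and so map $\HS$ to the components of the Taylor tower for long $2$-discs in the $3$-ball. Rationally, do homology spheres account for all components of the limit of that tower?

\item The construction of \S\ref{S:Loop} makes sense for framed disc bundles in any dimension. In dimensions at least four the tower converges, and one obtains families of actual long knots. Do these families detect all of Kontsevich's characteristic classes?
\end{itemize}

\end{document}
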